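\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\U}{\mathrm U}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\oX}{\overline X}
\newcommand{\oZ}{\overline Z}

\title[A Manin--Drinfeld theorem for boundary cycles]{A Manin--Drinfeld theorem for boundary cycles on unitary Shimura varieties}
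\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The toroidal boundary of a unitary Shimura variety of signature $(n+1,1)$ is a union of CM abelian varieties. Its primitive cycles of dimension $\ell\le n/2$ are indexed by a Hecke character and an automorphic representation $\pi$ of a definite unitary group. For anticyclotomic characters and tempered $\pi$, under a local condition at finitely many primes, we prove that the cycles of a given type vanish in the Chow group if and only if they vanish in cohomology. They always vanish when $2\ell\le n-2$. This gives motivic Eisenstein classes below the top degree. The rational equivalences are forced by the holomorphic anomaly of Kudla's generating series above the middle codimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin and Drinfeld \cite{Ma,Dr} proved that a divisor of degree zero supported on the cusps of a modular curve is torsion. Their theorem has two halves. Hecke operators kill the Abel--Jacobi invariant, and Abel's theorem turns this into a rational equivalence. For Shimura varieties of higher dimension, the first half belongs to the theory of Eisenstein cohomology. The second half is a case of the injectivity conjecture of Beilinson and Bloch \cite{Be}.

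\begin{conjecture}\label{conj}
Let $z$ be a linear combination of abelian subvarieties of the toroidal boundary of a unitary Shimura variety of signature $(n+1,1)$. If the cohomology class and the Abel--Jacobi invariant of $z$ vanish, then $z$ vanishes in the rational Chow group.
\end{conjecture}

Greer and Tayou \cite{GT} showed that, up to the middle codimension, boundary cycles correct the Kudla--Millson series \cite{KM} to a modular form in the cohomology of the compactification. They asked what happens in Chow groups and in higher codimension. We show that beyond the middle the series contains enough information to prove Conjecture \ref{conj} for a large class of cycles, of every dimension between $1$ and $n/2$.

\subsection{Main results}

Let $k\subset\C$ be an imaginary quadratic field and $V$ a Hermitian space over $k$ of signature $(n+1,1)$, with $n\ge2$. Write $V=ke\oplus M\oplus ke'$, where $e,e'$ are isotropic, $(e,e')=1$, and $M$ is their positive definite orthogonal complement. Put $G=\U(V)$ and $H=\U(M)$. For a neat level $K$, let $X_K$ be the complex Shimura variety, $\oX_K$ its toroidal compactification, and $\omega$ the class of the Hodge line bundle. Chow groups have complex coefficients.

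Consider a cycle $z=\sum_B i_{B*}z_B$, where $z_B$ is a linear combination of $\ell$-dimensional abelian subvarieties of the boundary component $B$. Call $z$ \emph{primitive} if each $z_B$ is killed by the first Chern class of the normal bundle of $B$. A homologically trivial $z$ is primitive, by the self-intersection formula. There are no nonzero primitive cycles for $\ell>n/2$, by hard Lefschetz. So we fix
\[1\le\ell\le n/2 .\]
As $K$ varies, the primitive cycles form a direct sum of induced representations $I(\chi,\pi)$ of $G(\A_f)$; see \S\ref{ss:bdry}. Here $\chi$ is a Hecke character of $k$ of finite order, and $\pi$ is the finite part of an automorphic representation of $H$ of highest weight $(1^\ell,0^{n-2\ell},(-1)^\ell)$. We write $I(\pi)=I(1,\pi)$. Twisting by characters of the determinant reduces every $\chi$ that is trivial on $\A_f^\times$ to this case.

We use the following local condition.
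\begin{itemize}
\item[(L)] At each prime $p$ that does not split in $k$, the theta lift of $\pi_p$ to the non-quasi-split unitary group in $2\ell$ variables is zero.
\end{itemize}

\begin{theorem}\label{t:main}
Suppose that every $\pi_p$ is tempered and that \textup{(L)} holds. Then the cycles in $I(\pi)$ are all rationally trivial if and only if they are all homologically trivial. Moreover:
\begin{enumerate}
\item if $2\ell\le n-2$, they are all rationally trivial;
\item if $2\ell=n$, they are all rationally trivial if and only if the standard $L$-function satisfies $L(\tfrac12,\pi)=0$.
\end{enumerate}
\end{theorem}

Condition (L) holds at unramified primes. By \cite[Theorem 4.1]{AG}, a tempered $\pi_p$ can violate it only if its parameter contains $S_{n-2\ell}\oplus S_{n-2\ell-2}\oplus\cdots$, where $S_j$ is the $j$-dimensional representation of $\mathrm{SL}_2$. Counting dimensions, (L) is automatic for tempered $\pi$ when $\ell\le n/2-\sqrt n$.

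On a modular curve, the Manin--Drinfeld theorem is equivalent to the existence of modular units. Here we obtain their analogues in higher Chow groups.

\begin{corollary}\label{c:motivic}
Let $\pi$ be as in Theorem \ref{t:main}. Assume that $2\ell\le n-2$, or that $2\ell=n$ and $L(\frac12,\pi)=0$. Then every element of $I(\pi)^K$ is the residue along the boundary of a class in $\CH^{n+1-\ell}(X_K,1)$.
\end{corollary}

The next theorem needs no hypothesis on $\pi$. A \emph{special boundary cycle} is a linear combination of primitive parts of intersections $E\cdot\oZ$. Here $E$ is a boundary divisor with $\chi=1$, and $\oZ$ is the closure of a Kudla special cycle of dimension $\ell+1$; see \S\ref{ss:special}.

\begin{theorem}\label{t:div}
\begin{enumerate}
\item Every special boundary cycle of dimension $\ell$ is rationally equivalent to $\omega^{n+1-2\ell}\cdot\oZ$, where $\oZ$ is a linear combination of special cycles of codimension $\ell$.
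\item Let $\pi$ be arbitrary. If all cycles in $I(\pi)$ are homologically trivial, then the special ones among them are rationally trivial.
\end{enumerate}
\end{theorem}

The tool behind these results is the following statement. It is the quasi-modularity part of \cite[Conjecture 1.7]{GT}.

\begin{theorem}\label{t:mod}
For $1\le g\le n+1$, the completed generating series \eqref{e:completed} of special cycles of codimension $g$ is a nearly holomorphic Hermitian modular form of weight $n+2$, with values in the Chow group of the compactification.
\end{theorem}

We do not prove Conjecture \ref{conj} in full. The method does not see characters $\chi$ that are nontrivial on $\A_f^\times$. It also does not treat individual homologically trivial cycles in an $I(\pi)$ whose image in cohomology is nonzero.

\subsection{Previous and related work}

Modularity in the Chow group of the open variety $X_K$ is due to Liu \cite{Liu} and Hofmann \cite{Ho} for divisors, following Borcherds \cite{Bo}. In higher codimension it follows from Zhang's method \cite{Zh} and the automatic convergence theorem of Raum \cite{Ra}; see also \cite{Xia,Po}. We use that theorem as stated in the preprint \cite{Ra}. On compactifications, see \cite{EGT} for divisors, \cite{BRZ} for zero-cycles, and \cite{GT} for cohomology classes of codimension at most $n/2$. Our completion is the one found in \cite{GT}. The proof of Theorem \ref{t:mod} combines it with Zhang's method and the embedding trick of \cite{YZZ}.

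Harder \cite{Ha} related the boundary of Shimura varieties to $L$-values and mixed motives. For unitary groups, see \cite{BC} for the Hodge theory of Picard surfaces and \cite{Gr} for residual Eisenstein cohomology. These works concern realizations. The point of Theorems \ref{t:main} and \ref{t:div} is that they give rational equivalences, in codimensions where Abel's theorem is not available.

\subsection{Strategy of proof}

Put $g=n+1-\ell$ and let $\lambda$ be a linear form on the Chow group in codimension $g$. Its restriction to primitive boundary cycles is a family $F$ of automorphic forms on $H$.
\begin{itemize}
\item By Theorem \ref{t:mod}, $\lambda$ gives a nearly holomorphic form $\Psi$ on $\U(g,g)$. After normalizing $\lambda$, the antiholomorphic derivative of $\Psi$ is a theta lift of $F$.
\item Primitivity makes this theta lift square integrable and coclosed. An exact coclosed form vanishes as soon as Stokes' theorem applies. The only obstruction comes from Fourier coefficients of rank at most $\ell$. This step is modelled on the pairing of Bruinier and Funke \cite{BF} in genus one.
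\item We recover $F$ from its theta lift by localizing at a cusp and using the Rallis inner product formula.
\end{itemize}

\subsection{Organization of the paper}

Section \ref{s:theta} treats theta series and their growth. Section \ref{s:geom} describes the boundary and the special cycles. Section \ref{s:anomaly} proves Theorem \ref{t:mod} and studies the anomaly. The remaining results are proved in Section \ref{s:proofs}.

\section{Nearly holomorphic theta series}\label{s:theta}

\subsection{Hermitian modular forms}

Let $G_g=\U(g,g)$ act on the Hermitian half-space. We write its points as $\tau=X+\sqrt{-1}\,Y$ and put $q^T=\exp(2\pi\sqrt{-1}\tr T\tau)$. Hermitian forms are linear in the first variable. For a Hermitian space $U$ and $x\in U^g$, put $T(x)=((x_j,x_i))_{ij}$.

Let $\cS(U^g)$ be the Schwartz space of $U(\A_f)^g$, on which $\U(U)(\A_f)$ acts linearly. Fix a Hecke character $\mu$ of $k$ that extends the quadratic character of $k/\Q$ and has $\mu_\infty(z)=\bar z/|z|$. Let $\rho$ be the Weil representation of $G_g(\A_f)$ on $\cS(U^g)$. We form it with $\mu^{\dim U}$ if $U$ is definite, and with $\mu^{\dim U-2}$ otherwise.

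A family $\Psi(\tau,\varphi)$, linear in $\varphi\in\cS(V^g)$ or $\varphi\in\cS(M^g)$, is \emph{modular} (of weight $n+2$) if
\[\Psi(\gamma\tau,\rho(\gamma)\varphi)=J(\gamma,\tau)\Psi(\tau,\varphi),\qquad J(\gamma,\tau)=\det(c\tau+d)^{n+1}\det(\bar c\,{}^t\tau+\bar d),\]
for all $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G_g(\Q)$. Its \emph{lift} to $G_g(\Q)\backslash G_g(\A)$ is
\[\Psi^\sharp(\gamma,\varphi)=J(\gamma_\infty,\sqrt{-1})^{-1}\Psi(\gamma_\infty\sqrt{-1},\rho(\gamma_f)\varphi).\]

\subsection{Polynomial weights}

Let $\cP_g$ be the space of polynomials in $x$ and $\bar x$, for $x\in M_\R^g$. In orthonormal coordinates put
\[\Delta_{ij}=\sum_{a=1}^n\frac{\partial^2}{\partial x_{ia}\partial\bar x_{ja}},\qquad p_Y=\exp\Big(-\frac1{4\pi}\sum_{i,j}(Y^{-1})_{ji}\Delta_{ij}\Big)p\quad(p\in\cP_g).\]
Let $\theta(\gamma,\varphi,p)$ be the theta function on $G_g(\Q)\backslash G_g(\A)$ attached to $\varphi\in\cS(M^g)$ and to the archimedean Schwartz function $p_{\mathbf 1}(x)e^{-2\pi\tr T(x)}$. This identifies $\cP_g$ with the Fock model, about which we recall three facts \cite{KV}.
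\begin{enumerate}
\item[(F1)] If $p(xa)=|\det a|^2p(x)$ for $a\in\mathrm{GL}_g(\C)$, then $\sum_{x\in M^g}\varphi(x)p_Y(x)q^{T(x)}$ is modular, with lift $\theta(\gamma,\varphi,p)$.
\item[(F2)] There is a basis $L_{ij}$ of the lowering operators $\mathfrak p^-$ which acts on $\cP_g$ by $\Delta_{ij}$. The conjugate $\overline L_{ij}\in\mathfrak p^+$ acts by multiplication by $(x_i,x_j)$, up to a constant independent of $i,j$.
\item[(F3)] If $W$ is an irreducible representation of $H(\R)$, then $(\cP_g\otimes W)^{H(\R)}$ is zero or an irreducible Harish-Chandra module.
\end{enumerate}

\subsection{Weights with values in differential forms}\label{ss:forms}

Let $\Lambda^{j,j}$ be the space of constant $(j,j)$-forms on $M_\R$, with its usual Hermitian product. Let $u$ be the variable in $M_\R$. For $x\in M_\R^g$, put
\[D=\sqrt{-1}\sum_a du_a\wedge d\bar u_a,\qquad \xi_i=d(u,x_i),\qquad f(x)=\bigwedge_{i=1}^g\big(\sqrt{-1}\,\xi_i\wedge\bar\xi_i\big).\]
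The polynomial $f$ satisfies the hypothesis of (F1).

Regard the $\xi_i,\bar\xi_i$ for a moment as free exterior variables, and $D$ as a central indeterminate. Let $\delta_{ij}$ be the contraction that removes the factor $\sqrt{-1}\,\xi_j\wedge\bar\xi_i$ from a monomial and kills monomials without this factor. The form $\xi_j$ is linear in $\bar x_j$ and $\bar\xi_i$ is linear in $x_i$. Hence $\Delta_{ij}$ acts on these expressions as $D\delta_{ij}$. Put $f_{ij}=\delta_{ij}f$ and
\[\varepsilon(x,Y)=D^{-1}\Big(1-\exp\Big(-\frac D{4\pi}\sum_{i,j}(Y^{-1})_{ji}\delta_{ij}\Big)\Big)f .\]
This is a polynomial in $\xi,\bar\xi,D$ that does not depend on $n$, and we evaluate it in $\Lambda^{g-1,g-1}$. The definition gives
\begin{equation}\label{e:eps}
f_Y=f-D\wedge\varepsilon,\qquad \varepsilon(x,aa^*)=\frac{\varepsilon(xa,\mathbf 1)}{|\det a|^2},\qquad \frac{\partial\varepsilon}{\partial(Y^{-1})_{ji}}=\frac{(f_{ij})_Y}{4\pi}.
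\end{equation}

Now suppose that $g=n+1-\ell$. Let
\[W=\ker(D\wedge{}:\Lambda^{g-1,g-1}\to\Lambda^{g,g})=D^{n-2\ell}\wedge\Lambda^{\ell,\ell}_{\rm prim}.\]
It is the irreducible representation of $H(\R)$ of highest weight $(1^\ell,0^{n-2\ell},(-1)^\ell)$. Let $\pr$ be the orthogonal projection onto $W$, and put
\[p_{ij}=\pr f_{ij}\in(\cP_g\otimes W)^{H(\R)}.\]

\begin{lemma}\label{l:forms}
\begin{enumerate}
\item We have $\sum_{i,j}(x_i,x_j)p_{ij}=0$ and $p_{11}=\pr f(x_2,\dots,x_g)\ne0$.
\item Let $\eta$ be a polynomial in $\xi,\bar\xi,D$ of bidegree $(g-1,g-1)$. Then $\pr\eta(x)=0$ if $x$ has rank less than $\ell$. If $x=x'A$ with $x'\in M_\R^\ell$ and $A\in\mathrm M_{\ell\times g}(\C)$, then
\[\pr\eta(x)=c(\eta,A)\,\pr(D^{n-2\ell}\wedge f(x'))\]
for a constant $c(\eta,A)$ independent of $x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The adjoint of $D\wedge{}$ contracts $\xi_j$ with $\bar\xi_i$, giving a fixed multiple of $(x_i,x_j)$. So $\sum(x_i,x_j)f_{ij}$ lies in the image of this adjoint, which is $W^\perp$. The forms $f(x_2,\dots,x_g)$ span $\Lambda^{g-1,g-1}$, so $p_{11}\neq0$.

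A monomial of $\eta$ is $D^{g-1-r}$ times a product of $r$ of the $\xi_i$ and $r$ of the $\bar\xi_i$. It vanishes if $r$ exceeds the rank of $x$. It lies in $W^\perp$ if $r<\ell$, since the Lefschetz decomposition is orthogonal. For $x=x'A$ only $r=\ell$ remains. Such a monomial is $D^{n-2\ell}\wedge f(x')$ times a constant built from two minors of $A$.
\end{proof}

\subsection{Growth on Siegel sets}

On a Siegel set of $G_g(\R)$, the matrix $X$ is bounded and $Y$ is comparable to $\mathrm{diag}(y_1,\dots,y_g)$, with $y_1\gg\dots\gg y_g\gg1$. The Haar measure is comparable to $\prod_i y_i^{2i-2g-1}\,dy_i/y_i$ times a measure on a compact set. Say that a function has \emph{size} $(w,r)$ if it is
\[O\big((y_1\cdots y_g)^{w/2}\exp(-c\,y_{g-r+1})\big)\]
for some $c>0$. The exponential is omitted when $r=0$. A product of functions of sizes $(w,r)$ and $(w',r')$ has size $(w+w',\max(r,r'))$.

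\begin{lemma}\label{l:size}
\begin{enumerate}
\item A function of size $(w,r)$ is integrable on the Siegel set if $w<2(g+r)$.
\item The part of $\theta(\gamma,\varphi,p)$ coming from the $x$ of rank at least $r$ has size $(n,r)$.
\item Let $\sum c(T)q^T$ be absolutely convergent, and supported on matrices $T\ge0$ of rank at least $r$ in a lattice. Then its product with $\det(Y)^{(n+2)/2}$ has size $(n+2,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponential controls the variables $y_i$ with $i>g-r$. Use the ratios $y_j/y_{j+1}$ as the other coordinates, with $y_{g+1}=1$. The exponent of the $j$-th ratio is
\[\sum_{i\le j}(w/2+2i-2g-1)=j(w/2+j-2g).\]
This is negative for $1\le j\le g-r$, which proves (1).

A matrix $T\ge0$ of rank at least $r\geq1$ has $T_{ii}\ne0$ for some $i\le g-r+1$. Hence $\tr TY\gg y_{g-r+1}$ for $T$ in a lattice. Splitting $e^{-2\pi\tr TY}$ into two factors gives (3). It also gives (2), because the term of $x$ is $O(\det(Y)^{n/2}e^{-\pi\tr T(x)Y})$.
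\end{proof}

At a fixed level, $G_g(\Q)\backslash G_g(\A)$ is covered by finitely many sets $\mathfrak S\gamma_f$, with $\mathfrak S$ a Siegel set. Translation by $\gamma_f$ only changes $\varphi$. So estimates on $\mathfrak S$ that hold for every $\varphi$ suffice for integrability.

\section{Unitary Shimura varieties and their boundary}\label{s:geom}

\subsection{Toroidal compactification}

Let $\mathbb D$ be the ball of negative lines in $V_\R$, and $X_K=G(\Q)\backslash\mathbb D\times G(\A_f)/K$. The stabilizer $P$ of $ke$ has unipotent radical $N$. Its Levi factor consists of the elements $d(t)m$, where $m\in H$, $d(t)e=te$ and $d(t)e'=\bar t^{-1}e'$. Let $|\cdot|$ be the normalized absolute value on the finite ideles $k_f^\times$. The modulus character of $P(\A_f)$ is $|t|^{n+1}$.

A point of $\mathbb D$ is spanned by $z=e'+u+we$, where $u\in M_\R$ and $2\,\mathrm{Re}\,w+(u,u)<0$. The boundary components $B_h$ are indexed by $h\in P(\Q)\backslash G(\A_f)/K$. As $K$ is neat, $\Gamma_h=P(\Q)\cap hKh^{-1}$ lies in $N(\Q)$. Its center translates $w$ by $\sqrt{-1}\,r_h\Z$ for some $r_h>0$. The function $\exp(2\pi w/r_h)$ is a local equation of $B_h$, and $B_h$ is the quotient of the $u$-space by a lattice in $M$. In particular $B_h$ is isogenous to $(\C/\mathcal O_k)^n$.

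The Hodge bundle is the tautological bundle, extended across $B_h$ by the section $z$. Thus $\omega$ restricts to zero on $B_h$.

The algebra generated by the symmetric divisors of an abelian variety injects into cohomology \cite{OS,Mo}. For $B_h$ its image is $\bigoplus_j\Lambda^{j,j}$, so we regard $\Lambda^{j,j}$ as a subspace of $\CH^j(B_h)$. Translations by torsion points act trivially on Chow groups. Hence this subspace contains all torsion translates of abelian subvarieties of codimension $j$. The normal bundle of $B_h$ has cohomology class $-D/r_h$; compare \cite[\S3.3]{GT}. This equality also holds in the Chow group, because $-1\in H(\Q)$ normalizes a subgroup of finite index in $\Gamma_h$.

\subsection{Boundary cycles}\label{ss:bdry}

Put $\CH^g=\varinjlim_K\CH^g(\oX_K)$. The transition maps are injective. An element $\gamma=d(t)m\in P(\Q)$ sends $u$ to $\bar tmu$, and $r_{\gamma h}=t\bar t\,r_h$. Let $\cB$ be the space of smooth functions $\alpha:G(\A_f)\to\Lambda^{g-1,g-1}$ such that
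\begin{equation}\label{e:B}
\alpha(\nu\, d(t)m\,h)=|t|^g\,m\alpha(h)\qquad(\nu\in N(\A_f),\ t\in k^\times,\ m\in H(\Q)).
\end{equation}
With $i_h$ the inclusion of $B_h$, define
\[\iota(\alpha)=\sum_h r_h\,i_{h*}\alpha(h).\]
The factors $r_h$ account for ramification. So $\iota:\cB\to\CH^g$ is independent of $K$ and is $G(\A_f)$-equivariant. The self-intersection formula reads
\begin{equation}\label{e:self}
i_h^*\iota(\alpha)=-D\wedge\alpha(h).
\end{equation}

Let $g=n+1-\ell$. The primitive cycles are the $\iota(\alpha)$ for which $\alpha$ takes values in $W$. Let $\cB^\perp\subset\cB$ consist of the functions with values in $W^\perp$.

Let $\cA$ be the space of smooth functions $F:H(\A_f)\to W$ with $F(\gamma m)=\gamma F(m)$ for $\gamma\in H(\Q)$. It is unitary, and it is the direct sum of its isotypic components $\cA[\pi]$. The $W$-valued part of $\cB$ is the sum of the unnormalized inductions
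\[I(\chi,\pi)=\mathrm{Ind}_{P(\A_f)}^{G(\A_f)}\big(\chi|\cdot|^g\boxtimes\cA[\pi]\big),\]
where $\chi$ runs over the characters of $k^\times\backslash k_f^\times$. Put
\[I=\mathrm{Ind}(|\cdot|^g\boxtimes\cA),\qquad I^*=\mathrm{Ind}(|\cdot|^\ell\boxtimes\cA),\qquad I^*(\pi)=\mathrm{Ind}(|\cdot|^\ell\boxtimes\cA[\pi]).\]
Since $g+\ell=n+1$, there is a perfect sesquilinear pairing between $I$ and $I^*$:
\[\langle\beta,F\rangle=\int_{P(\A_f)\backslash G(\A_f)}\langle\beta(h),F(h)\rangle_\cA\,dh .\]

\subsection{Special cycles}\label{ss:special}

Let $r\geq1$, and let $x\in V^r$ span a positive definite subspace $U_x$. For $h\in G(\A_f)$, let $\oZ(x,h)$ be the direct image in $\oX_K$ of the compactified Shimura variety of $G_x=\U(U_x^\perp)$ of level $G_x(\A_f)\cap hKh^{-1}$, translated by $h$. For $\varphi\in\cS(V^r)^K$, define
\[\oZ(T,\varphi)=\sum_x\ \sum_{h\in G_x(\A_f)\backslash G(\A_f)/K}\varphi(h^{-1}x)\,\oZ(x,h)\cdot(-\omega)^{r-\dim U_x}\in\CH^r .\]
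The first sum runs over the $G(\Q)$-orbits of such $x$ with $T(x)=T$. Let $R^r$ be the span of these classes.

For $h\in G(\A_f)$, define $\varphi_h\in\cS(M^r)$ by
\[\varphi_h(x)=\int_{k_f^r}\varphi\big(h^{-1}(x+ae)\big)\,da,\qquad \vol(\widehat{\mathcal O}_k)=|\mathrm{disc}\,k|^{-1/2}.\]
The map $\varphi\mapsto\varphi_h$ is surjective and intertwines the Weil representations. Also $\varphi_{\nu d(t)mh}=|t|^r\,m\varphi_h$ for all $\nu d(t)m\in P(\A_f)$.

\begin{lemma}\label{l:restrict}
\begin{enumerate}
\item $i_h^*\oZ(T,\varphi)=\sum_{x\in M^r,\,T(x)=T}\varphi_h(x)f(x)$.
\item Let $U$ be positive definite, and let $j$ be the map from the compactified Shimura variety of $V$ to that of $V\oplus U$. For $\varphi'\in\cS(U^r)$,
\[j^*\oZ(T,\varphi\otimes\varphi')=\sum_{y\in U^r}\varphi'(y)\,\oZ(T-T(y),\varphi).\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $z$ is orthogonal to a vector $v$, then $|(v,e)|^2\,|(z,z)|\le(v,v)$. So for fixed $T$ and $\varphi$, only tuples $x+ae$ with $x\in M^r$ and $a\in k^r$ contribute near $B_h$. Their equations are
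\begin{equation}\label{e:branch}
(u,x_i)+\bar a_i=0\qquad(1\le i\le r).
\end{equation}
If $T$ is singular, both sides of (1) vanish. Otherwise \eqref{e:branch} cuts out transversally a torsion translate of an abelian subvariety of $B_h$. Sum over $a$ with weights $\varphi(h^{-1}(x+ae))$. The class obtained is $f(x)$ times the density of these weights, and the density is $\varphi_h(x)$.

On the open varieties, (2) is the usual pullback formula \cite{YZZ,Liu}. The branch of $x+y$ meets the smaller variety cleanly along the branch of $x$, and the excess bundle is a sum of copies of the dual Hodge bundle. The equations \eqref{e:branch} are sections of the extended dual Hodge bundle. They are affine in $u$ and do not involve $w$. So the same description holds along the boundary, and no component of the intersection lies in it. The excess intersection formula gives (2).
\end{proof}

Let $g=n+1-\ell$. For $r\in\{\ell,g-1\}$, $\varphi\in\cS(M^r)$ and $T$ positive definite of size $r$, define $z_r(T,\varphi)\in\cA$ by
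\[z_r(T,\varphi)(m)=\sum_{x\in M^r,\ T(x)=T}\varphi(m^{-1}x)\,\pr\big(D^{g-1-r}\wedge f(x)\big).\]
Let $I^{\rm sp}\subset I$ be spanned by the functions $h\mapsto c(h)\,z_{g-1}(T,\varphi_h)$, for $c\in\mathrm{Ind}(|\cdot|\boxtimes1)$ and $\varphi\in\cS(V^{g-1})$. By Lemma \ref{l:restrict}, these give the primitive parts of the products $\big(\sum_h c(h)r_hB_h\big)\cdot\oZ(T,\varphi)$. The special boundary cycles are the elements of $\iota(I^{\rm sp})$.

\begin{lemma}\label{l:pairing}
If $\iota(I(\pi))$ is homologically trivial, then $\cA[\pi]$ is orthogonal to every $z_\ell(T,\varphi)$.
\end{lemma}

\begin{proof}
Let $\beta\in I$ and $\varphi\in\cS(V^\ell)$ be fixed by $K$. The function $F(h)=z_\ell(T,\varphi_h)$ lies in $I^*$. By Lemma \ref{l:restrict} and the Hodge--Riemann relations, the degree of $\iota(\beta)\cdot\oZ(T,\bar\varphi)$ is a nonzero multiple of
\[\sum_h r_h\vol(B_h)\,\langle\beta(h)(1),F(h)(1)\rangle_W .\]
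Now $r_h\vol(B_h)$ is the covolume of $\Gamma_h$ in $N(\R)$. It is inversely proportional to the volume of $N(\A_f)\cap hKh^{-1}$. So the sum is a nonzero multiple of $\langle\beta,F\rangle$. If this vanishes for all $\beta\in I(\pi)$, then $F(1)$ is orthogonal to $\cA[\pi]$. We conclude by the surjectivity of $\varphi\mapsto\varphi_h$ at $h=1$.
\end{proof}

\section{The completed series and its anomaly}\label{s:anomaly}

\subsection{Modularity in the Chow group}

For $1\le g\le n+1$ and $\varphi\in\cS(V^g)$, put
\begin{equation}\label{e:completed}
\widehat\Phi_V(\tau,\varphi)=\sum_T\oZ(T,\varphi)q^T+\iota\Big(h\mapsto\sum_{x\in M^g}\varphi_h(x)\varepsilon(x,Y)q^{T(x)}\Big).
\end{equation}
We denote the first sum by $\Phi_V$. Theorem \ref{t:mod} asserts that $\lambda(\widehat\Phi_V)$ converges absolutely and is modular, for every linear form $\lambda$ on $\CH^g$.

We use two known results. First, the series of special divisors is modular in the Picard group of an open unitary Shimura variety of signature $(p,1)$ \cite{Liu,Ho}. Second, every symmetric formal Fourier--Jacobi series of genus $g$ and cogenus $g-1$, of any weight and arithmetic type, is the expansion of a Hermitian modular form \cite[Theorem C]{Ra}.

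\begin{proof}[Proof of Theorem \ref{t:mod}]
\emph{Step 1: if $n\ge2g$, then $\Phi_V$ is modular in $\CH^g/\iota(\cB)$.} For $g=1$ this is the first result above. For $g\ge2$ we follow \cite{Zh,Liu} and \cite[\S5]{Ra}, keeping track of the boundary.

Write a tuple as $(x_1,y)$ with $y\in V^{g-1}$, and decompose $x_1$ along $U_y^\perp\oplus U_y$. This expresses each Fourier--Jacobi coefficient of $\Phi_V$ of cogenus $g-1$ as a finite sum of terms
\[(-\omega)^{g-1-\dim U_y}\cdot j_*\Phi_{U_y^\perp}(\tau_{11},\varphi')\cdot\vartheta_{U_y}(\varphi'').\]
Here $\Phi_{U_y^\perp}$ is the series of divisors on the compactified Shimura variety of $U_y^\perp$, which $j$ maps to $\oX_K$. The factor $\vartheta_{U_y}$ is a Jacobi theta series of the definite space $U_y$.

The series $\Phi_{U_y^\perp}$ is modular modulo boundary divisors. The map $j$ sends each of these onto a torsion translate of an abelian subvariety of some $B_h$, and $\omega$ kills such a class. So modulo $\iota(\cB)$, the Fourier--Jacobi coefficients are Jacobi forms and transform correctly under $\U(1,1)(\Q)$. The transformation law under the Siegel parabolic follows from the definition of $\oZ(T,\varphi)$.

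Apply \cite[Theorem C]{Ra} to the finite-dimensional representation of $G_g(\Z)$ generated by $\varphi$. It shows that the series converges. The two subgroups above generate $G_g(\Q)$, so the series is modular.

\emph{Step 2: the theorem holds if $n\ge2g$.} By Lemma \ref{l:restrict}, \eqref{e:self} and \eqref{e:eps},
\[i_h^*\widehat\Phi_V(\tau,\varphi)=\sum_x\varphi_h(x)f_Y(x)q^{T(x)}.\]
This is modular by (F1). As $n\ge2g$, the map $D\wedge{}$ is injective on $\Lambda^{g-1,g-1}$. By \eqref{e:self}, a class is therefore determined by its image in $\CH^g/\iota(\cB)$ together with its restrictions to the $B_h$. Both images of $\widehat\Phi_V$ are modular.

\emph{Step 3: the general case.} Choose a positive definite $U$ with $n+\dim U\ge2g$, and put $\vartheta(\tau,\varphi')=\sum_{y\in U^g}\varphi'(y)q^{T(y)}$. We claim that
\begin{equation}\label{e:pull}
j^*\widehat\Phi_{V\oplus U}(\tau,\varphi\otimes\varphi')=\widehat\Phi_V(\tau,\varphi)\,\vartheta(\tau,\varphi').
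\end{equation}
For the first term of \eqref{e:completed} this is Lemma \ref{l:restrict}. For the second, take the level of $V$ to be induced from that of $V\oplus U$. The widths $r_h$ then agree, and $j$ is transversal to the boundary. Moreover $(\varphi\otimes\varphi')_h=\varphi_h\otimes\varphi'$ for $h\in G(\A_f)$, and $\varepsilon(x+y,Y)$ restricts to $\varepsilon(x,Y)$ on $M_\R$. This proves the claim.

By Step 2, the formal product $\lambda(\Phi_V)\vartheta$ converges absolutely. Fix $Y$, and let $\varphi'$ be the characteristic function of a sufficiently sparse lattice. Then $\vartheta-1$ has norm less than $1$ in the Banach algebra of series supported on $T\geq0$ with $\sum|c(T)|e^{-2\pi\tr TY}<\infty$. So $\vartheta$ is invertible there, and $\lambda(\Phi_V)$ converges absolutely at $Y$. Dividing \eqref{e:pull} by $\vartheta$ gives the transformation law.
\end{proof}

\subsection{The anomaly as a theta lift}

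From now on $g=n+1-\ell$. For $\varphi\in\cS(M^g)$ and $F\in\cA$, put
\[\Theta_{ij}(\varphi,F)(\gamma)=\int_{H(\Q)\backslash H(\A_f)}\langle\theta(\gamma,m\varphi,p_{ij}),F(m)\rangle_W\,dm .\]
For $\varphi\in\cS(V^g)$ and $F\in I^*$, put
\[\Theta^V_{ij}(\varphi,F)=\int_{P(\A_f)\backslash G(\A_f)}\Theta_{ij}(\varphi_h,F(h))\,dh .\]
The last integral is a finite sum. We write $\Theta$ and $\Theta^V$ for the matrices with these entries.

\begin{lemma}\label{l:L2}
Let $\varphi\in\cS(M^g)$ and $F\in\cA[\pi]$.
\begin{enumerate}
\item $\sum_{i,j}\overline L_{ij}\Theta_{ij}(\varphi,F)=0$.
\item $\Theta(\varphi,F)$ has size $(n,\ell)$ and is square integrable. It has size $(n,\ell+1)$ if $\cA[\pi]$ is orthogonal to every $z_\ell(T,\varphi')$.
\item If $F'\in\cA[\pi']$ with $\pi'\not\simeq\pi$, then $\Theta(\varphi,F)$ and $\Theta(\varphi',F')$ are orthogonal in $L^2$.
\end{enumerate}
\end{lemma}

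\begin{proof}
Part (1) follows from (F2) and Lemma \ref{l:forms}(1).

By Lemma \ref{l:forms}(2), tuples of rank less than $\ell$ do not contribute to $\Theta$. Lemma \ref{l:size} then gives size $(n,\ell)$. It also gives square integrability, since $2n<2(g+\ell)$.

A matrix $T\geq0$ of rank $\ell$ can be written $A^*T'A$, with $T'$ positive definite of size $\ell$ and $A\in\mathrm M_{\ell\times g}(k)$. The solutions of $T(x)=T$ are the $x'A$ with $T(x')=T'$. By Lemma \ref{l:forms}(2), the $T$-th Fourier coefficient of $\Theta$ is a multiple of $\langle z_\ell(T',\varphi'),F\rangle$, where $\varphi'(x')=\varphi(x'A)$. This proves (2).

For (3) we argue as in \cite[\S7]{KR}. Choose $p$ with $\pi_p\not\simeq\pi'_p$. The lifts of $\cA[\pi]$ span a unitarizable representation of $G_g(\Q_p)$. It is a sum of quotients of the big theta lift of $\pi_p$, which has finite length. So it is a multiple of the small theta lift of $\pi_p$. By Howe duality \cite{GTa,Mi}, the small lifts of $\pi_p$ and $\pi'_p$ are not isomorphic unless both are zero.
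\end{proof}

Call a linear form $\lambda$ on $\CH^g$ \emph{normalized} if it is invariant under some $K$ and kills $\iota(\cB^\perp)$. It determines $F_\lambda\in I^*$ by
\[\lambda(\iota\beta)=\langle\beta,F_\lambda\rangle\qquad(\beta\in I).\]
Let $F_\lambda^\pi$ be the component of $F_\lambda$ in $I^*(\pi)$.

\begin{proposition}\label{p:stokes}
Let $\lambda$ be normalized and $\varphi\in\cS(V^g)$.
\begin{enumerate}
\item If $\lambda$ kills $\omega^{g-\ell}R^\ell$, then $\Theta^V(\varphi,F_\lambda)=0$.
\item If $\cA[\pi]$ is orthogonal to every $z_\ell(T,\varphi')$, then $\Theta^V(\varphi,F^\pi_\lambda)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Psi=\lambda(\widehat\Phi_V(\cdot,\varphi))$, which is modular by Theorem \ref{t:mod}. On nearly holomorphic functions, the lowering operator is differentiation with respect to the entries of $Y^{-1}$ \cite[\S13]{Sh}. It kills the first term of \eqref{e:completed}. By \eqref{e:eps}, it replaces $\varepsilon$ in the second term by a multiple of $(f_{ij})_Y$. Since $\lambda$ is normalized, we may replace $f_{ij}$ by $p_{ij}$. Thus, for a constant $c\neq0$,
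\begin{equation}\label{e:anomaly}
L_{ij}\Psi^\sharp=c\,\Theta^V_{ij}(\varphi,F_\lambda).
\end{equation}
Let $\Theta'$ be $\Theta^V(\varphi,F_\lambda)$ in case (1) and $\Theta^V(\varphi,F_\lambda^\pi)$ in case (2). Put $u_{ij}=\Psi^\sharp\,\overline{\Theta'_{ij}}$. By \eqref{e:anomaly} and Lemma \ref{l:L2}(1),
\begin{equation}\label{e:div}
\sum_{i,j}L_{ij}u_{ij}=c\sum_{i,j}\Theta^V_{ij}(\varphi,F_\lambda)\,\overline{\Theta'_{ij}} .
\end{equation}
The right side is integrable.

We check that each $u_{ij}$ is integrable. By \eqref{e:eps} and Lemma \ref{l:forms}(2), the estimate in Lemma \ref{l:size}(2) applies to the contribution of the second term of \eqref{e:completed} to $\Psi^\sharp$, and gives size $(n,\ell)$. Its product with $\overline{\Theta'}$ has size $(2n,\ell)$.

The first term has size $(n+2,0)$ in general. In case (1) it has size $(n+2,\ell+1)$, because $\oZ(T,\varphi)\in\omega^{g-\ell}R^\ell$ when $T$ has rank at most $\ell$. In case (2), $\Theta'$ has size $(n,\ell+1)$. In both cases the product has size $(2n+2,\ell+1)$. As $g+\ell=n+1$, both sizes $(2n,\ell)$ and $(2n+2,\ell+1)$ are integrable by Lemma \ref{l:size}.

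Take an exhaustion of $G_g(\Q)\backslash G_g(\A)$ by compact sets, and convolve their characteristic functions on the right with a fixed bump function. This gives cutoff functions that tend to $1$, whose first derivatives are uniformly bounded and tend to $0$. Integrate \eqref{e:div} against them by parts. By dominated convergence, $\Theta^V(\varphi,F_\lambda)$ is orthogonal to $\Theta'$. This proves (1). With Lemma \ref{l:L2}(3), it proves (2).
\end{proof}

\subsection{Recovering the linear form}

\begin{lemma}\label{l:local}
The functions $h\mapsto\varphi_h(0)$, for $\varphi\in\cS(V)$, exhaust $\mathrm{Ind}(|\cdot|\boxtimes1)$. The same holds over any finite set of primes.
\end{lemma}

\begin{proof}
We have $\varphi_h(0)=\int\varphi(a\,h^{-1}e)\,da$. At a prime $p$, the orbit $G(\Q_p)e$ is open in the isotropic cone. So every locally constant function with compact support on the orbit is the restriction to the cone of a Schwartz function. The orbit is a $k_p^\times$-bundle over $P(\Q_p)\backslash G(\Q_p)$, and integration along its fibers is surjective. For almost all $p$, the characteristic function of a lattice gives the spherical vector.
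\end{proof}

\begin{proposition}\label{p:inj}
Let $F\in I^*$ satisfy $\Theta^V(\varphi,F)=0$ for all $\varphi\in\cS(V^g)$.
\begin{enumerate}
\item For every $h$, the representation generated by $F(h)$ has zero theta lift to $G_{g-1}$. Moreover $F$ is orthogonal to $I^{\rm sp}$.
\item If $F\in I^*(\pi)$, where $\pi$ is tempered and satisfies \textup{(L)}, then $F=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $\varphi=\phi\otimes\varphi'$ with $\phi\in\cS(V)$ and $\varphi'\in\cS(V^{g-1})$. The polynomial $p_{11}$ does not involve $x_1$. So on $G_1\times G_{g-1}$ the theta function factors as
\[\theta(\gamma_1,m\phi_h,1)\,\theta(\gamma',m\varphi'_h,\pr f).\]
Taking the constant term of $\Theta^V_{11}$ in $\gamma_1$ gives
\[\int_{P(\A_f)\backslash G(\A_f)}\phi_h(0)\int_{H(\Q)\backslash H(\A_f)}\langle\theta(\gamma',m\varphi'_h,\pr f),F(h)(m)\rangle\,dm\,dh=0 .\]
By Lemma \ref{l:local}, the inner integral vanishes for every $h$. Here $\varphi'_h$ is an arbitrary element of $\cS(M^{g-1})$. Since $\pr f\ne0$, (F3) shows that the whole theta lift vanishes.

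The inner integral is the lift of a nearly holomorphic form. Its holomorphic part is $\sum_T\langle z_{g-1}(T,\varphi'_h),F(h)\rangle q^T$. These coefficients therefore vanish, and $F$ is orthogonal to $I^{\rm sp}$.

(2) Let $\cA'\subset\cA[\pi]$ be generated by the values of $F$. By (1) and the tower property, its theta lifts to $G_r$ vanish for $r<g$, and its lift to $G_g$ is cuspidal. Choose a finite set $S$ of primes outside which $F$ and all the data are unramified. Then $F$ is determined by its restriction to $G(\Q_S)$. We take all vectors below to be the standard unramified ones outside $S$.

For $r\in\{g-1,g\}$, define as in \cite{Li} a Hermitian form on $\cS(M(\Q_S)^r)\otimes\overline{\cA'}$ by
\[Q_r(\psi\otimes\overline F_1,\psi'\otimes\overline F_2)=\int_{H(\Q_S)}\langle m\psi,\psi'\rangle\,\overline{\langle mF_1,F_2\rangle}\,dm .\]
We need two known facts about this local doubling integral.

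First, it converges absolutely, because $\pi$ is tempered and $2r\ge n$. It is nonzero on $\pi$ exactly when the local theta lift of $\pi_p$ to $G_r(\Q_p)$ is nonzero for all $p\in S$; see \cite{HKS}, \cite[\S8]{Ya} and \cite[\S11]{GQT}. These lifts are nonzero for $r=g-1=n-\ell$. At split primes this holds because $2r\geq n$ \cite{Mi}. At the other primes, the dimensions of first occurrence in the two Witt towers add up to $2n+2$ \cite{SZ}. By (L), the one in the non-split tower is at least $2\ell+2$.

Second, we have $n<2g\le2n$, so the Rallis inner product formula \cite[Theorem 1.2]{GQT} applies. It gives
\[\big\langle\Theta_{11}(\psi,F_1),\Theta_{11}(\psi',F_2)\big\rangle=c'\,L^S\big(\tfrac{2g-n+1}2,\pi\big)\,Q_g(\psi\otimes\overline F_1,\psi'\otimes\overline F_2).\]
It is stated for irreducible subspaces of $\cA'$, and it extends to $\cA'$ by polarization. The constant $c'$ is nonzero, since the integral over the compact group $H(\R)$ is a positive multiple of $\|p_{11}\|^2$. The $L$-value is an absolutely convergent Euler product, since $2g-n+1\ge3$. So it is nonzero too.

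Put
\[t=\int_{P(\Q_S)\backslash G(\Q_S)}\phi_h\otimes\varphi'_h\otimes\overline{F(h)}\,dh .\]
The hypothesis and the inner product formula give $Q_g(t,\psi\otimes t')=0$, for all $\psi\in\cS(M(\Q_S))$ and $t'\in\cS(M(\Q_S)^{g-1})\otimes\overline{\cA'}$. Replace $\phi(x)$ by $\phi(ax)$ with $a\in\Q_S^\times$. Up to a scalar, this replaces $\phi_h(x)$ by $\phi_h(ax)$. As $a\to0$, the function $m\mapsto\langle m\phi_h(a\,\cdot),\psi\rangle$ stays bounded and tends pointwise to $\phi_h(0)\int\bar\psi$. The integral $Q_{g-1}$ converges absolutely. Choosing $\int\psi\neq0$, dominated convergence gives
\[\int_{P(\Q_S)\backslash G(\Q_S)}\phi_h(0)\,Q_{g-1}\big(\varphi'_h\otimes\overline{F(h)},t'\big)\,dh=0 .\]
By Lemma \ref{l:local}, $Q_{g-1}(\varphi'_h\otimes\overline{F(h)},t')=0$ for all $h$, $\varphi'$ and $t'$. If some $F(h)$ were nonzero, then $Q_{g-1}$ would vanish on the representation of $H(\Q_S)$ that it generates. This contradicts the first fact.
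\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

We first observe that normalized linear forms detect the relations we want.

\begin{lemma}\label{l:dual}
Let $C$ be either $0$ or $\omega^{g-\ell}R^\ell$, and let $\beta\in I$. Suppose that $\lambda(\iota\beta)=0$ for every normalized $\lambda$ that kills $C$. Then $\iota\beta\in C$.
\end{lemma}

\begin{proof}
The space $C+\iota(\cB^\perp)$ is stable under $G(\A_f)$. If it did not contain $\iota\beta$, some linear form would kill it and not $\iota\beta$. Averaging over a group $K$ that fixes $\beta$ would make this form normalized. So $\iota\beta=y+\iota\alpha$, with $y\in C$ and $\alpha\in\cB^\perp$.

Restrict to $B_h$. The class $\iota\beta$ restricts to zero by \eqref{e:self}. So does $y$, because $g>\ell$. Hence $D\wedge\alpha(h)=0$. As $\alpha(h)\in W^\perp$, we get $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:div}]
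(1) Let $\beta\in I^{\rm sp}$, and let $\lambda$ be normalized and kill $\omega^{g-\ell}R^\ell$. By Propositions \ref{p:stokes}(1) and \ref{p:inj}(1), we have $\lambda(\iota\beta)=\langle\beta,F_\lambda\rangle=0$. Lemma \ref{l:dual} gives $\iota\beta\in\omega^{g-\ell}R^\ell$, and $g-\ell=n+1-2\ell$.

(2) Let $\beta\in I^{\rm sp}\cap I(\pi)$, and let $\lambda$ be normalized. By Lemma \ref{l:pairing}, Proposition \ref{p:stokes}(2) applies. Proposition \ref{p:inj}(1) then gives $\lambda(\iota\beta)=\langle\beta,F_\lambda^\pi\rangle=0$. By Lemma \ref{l:dual}, $\iota\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Consider the following statements.
\begin{enumerate}
\item[(a)] $\iota(I(\pi))=0$ in $\CH^g$.
\item[(b)] $\iota(I(\pi))$ is homologically trivial.
\item[(c)] $\cA[\pi]$ is orthogonal to every $z_\ell(T,\varphi)$.
\item[(d)] The theta lift of $\cA[\pi]$ to $G_\ell$ is zero.
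\end{enumerate}
Statement (a) implies (b), and (b) implies (c) by Lemma \ref{l:pairing}. Assume (c). By Propositions \ref{p:stokes}(2) and \ref{p:inj}(2), $F^\pi_\lambda=0$ for every normalized $\lambda$. Lemma \ref{l:dual} gives (a).

The polynomial $\pr(D^{n-2\ell}\wedge f)$ in $\ell$ vectors is nonzero. It is killed by every $\Delta_{ij}$, by the Lefschetz decomposition. The lift of $F\in\cA$ with this weight is therefore $\sum_T\langle z_\ell(T,\varphi),F\rangle q^T$. By (F3), statements (c) and (d) are equivalent. So all four statements are equivalent, and it remains to decide when (d) holds.

Suppose that (d) fails. At a split prime $p$, the representation $\pi_p$ of $\mathrm{GL}_n(\Q_p)$ is then a theta lift from $\mathrm{GL}_{2\ell}(\Q_p)$. If $2\ell<n$, its parameter contains $|\cdot|^{(n-2\ell-1)/2}$ \cite{Mi}. For $2\ell\le n-2$ this contradicts temperedness, which proves (1).

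Finally let $2\ell=n$. The lifts to $G_r$ vanish for $r<\ell$, because $W$ has no nonzero vector fixed by $\U(n-r)$. So the lift to $G_\ell$ is cuspidal. By the Rallis inner product formula in equal rank (\cite{Ya}; see also the introduction of \cite{GQT}), its Petersson product is a nonzero multiple of $L(\frac12,\pi)$ times a product of normalized local doubling integrals. These are nonzero at the primes by (L), as in the proof of Proposition \ref{p:inj}, since now $\ell=g-1$. The archimedean integral is nonzero because $H(\R)$ is compact and $(\cP_\ell\otimes W)^{H(\R)}\ne0$. Hence (d) holds if and only if $L(\frac12,\pi)=0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:motivic}]
The localization sequence \cite{Bl}
\[\CH^g(X_K,1)\longrightarrow\bigoplus_h\CH^{g-1}(B_h)\longrightarrow\CH^g(\oX_K)\]
is exact. By Theorem \ref{t:main}, the second map kills $(r_h\beta(h))_h$ for every $\beta\in I(\pi)^K\subset\cB$.
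\end{proof}

\end{document}
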